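\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\p{\partial}\def\al{\alpha}\def\be{\beta}\def\de{\delta}\def\ga{\gamma}
\def\ka{\kappa}\def\om{\omega}\def\Om{\Omega}\def\si{\sigma}\def\ve{\varepsilon}
\def\vp{\varphi}\def\les{\lesssim}\def\f{\frac}
\def\A{\mathcal A}\def\R{\mathcal R}\def\E{\mathcal E}\def\F{\mathcal F}
\def\G{\mathcal G}\def\HH{\mathcal H}\def\N{\mathcal N}\def\LL{\mathcal L}
\def\W{\mathbf W}\def\B{\mathsf B}\def\C{\mathsf C}\def\Sp{\mathbb S^{d-1}}
\def\diag{\operatorname{diag}}

\begin{document}
\title{Global shock fronts and Landau's law of decay for multidimensional conservation laws with short pulse initial data}
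\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Short pulses are known to form shocks in finite time. We determine the long time behavior of a short pulse led by a shock. For a class of symmetrizable systems of conservation laws in two and three space dimensions, a weak shock which starts from an arbitrary closed surface of positive curvature, and is followed by a short expansive pulse, is shown to exist for all time. The solution remains smooth in a wave zone behind the front and converges to the front part of an $N$-wave. The shock strength decays like $t^{-1}(\log t)^{-1/2}$ in 3D and like $t^{-3/4}$ in 2D, as Landau and Whitham predicted. The class contains the full compressible Euler equations and the 3D steady supersonic Euler equations. No symmetry is assumed, and the flow need not be irrotational or isentropic.
\end{abstract}

\noindent{\bf Keywords:} Short pulse initial data, shock front, global existence, Landau's law, compressible Euler equations

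\noindent{\bf Mathematical Subject Classification:} 35L65, 35L67, 35Q31

\tableofcontents

\section{Introduction}

We study the system of conservation laws
\begin{equation}\label{sys}
\p_tU+\sum_{j=1}^d\p_jf^j(U)=0,\qquad t\ge1,\quad x\in\mathbb R^d,\quad d\in\{2,3\},
\end{equation}
for $U\in\mathbb R^m$ near $0$, with smooth fluxes and $f^j(0)=0$.

For the equation $-(1+(\p_t\phi)^p)\p_t^2\phi+\Delta\phi=0$, Lu and Yin \cite{LY} proved that a sufficiently compressive outgoing pulse of width $\de$ and amplitude $\p\phi\sim\de^{1-\ve_0}$ forms a shock if $p\le 1/(1-\ve_0)$. For larger $p$ the solution stays smooth \cite{DLY}. Like the formation theorems in \cite{Al,Ch1,DXY,MY,Sp}, the result of \cite{LY} ends where the shock appears. The results on shock development \cite{Ch2,Yin} and the general theory of shock fronts \cite{FM,Ma1,Me3} are local in time. The later life of the shock was predicted by Landau \cite{La} and Whitham \cite{Wh1,Wh2}: an expanding weak shock should persist and decay at a universal rate, faster than a linear wave. We prove this prediction for the leading shock of a short pulse.

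Put $A(U,\xi)=\sum_j\xi_jDf^j(U)$. We make the following assumptions.
\begin{itemize}
\item[(H1)] There is a smooth positive definite symmetric matrix $S(U)$ such that every $S\,Df^j$ is symmetric. The eigenvalues of $A(U,\xi)$ have constant multiplicities for $\xi\ne0$.
\item[(H2)] The largest eigenvalue $\lambda(U,\xi)$ is simple and genuinely nonlinear for $\xi\neq0$.
\item[(H3)] For $\om\in\Sp$, the function $h=\lambda(0,\cdot)$ satisfies $h(\om)>0$, and $D^2h(\om)$ is positive definite on $\om^\perp$.
\end{itemize}

Let $\Gamma\subset\mathbb R^d$ be a smooth closed convex hypersurface with positive principal curvatures, and let $x_\Gamma(\om)$ be its point with outer normal $\om$. The ray coordinates $(\rho,\om)$ are defined near and outside $\Gamma$ by
\[
x=x_\Gamma(\om)+(\rho-1)\nabla h(\om).
\]
The area of a ray tube is measured by
\[
J(\rho,\om)=\det\big(Dx_\Gamma+(\rho-1)D^2h\big)/\det Dx_\Gamma ,
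\]
where the determinants are taken on $\om^\perp$. This is a polynomial in $\rho$ with leading term $J_\infty(\om)\rho^{d-1}$, $J_\infty>0$. If $h=|\xi|$ and $\Gamma$ is the unit sphere, then $\rho=|x|$ and $J=\rho^{d-1}$.

From now on $\xi=\om/h(\om)$. Let $r(\om)$ and $l(\om)$ be the right and left eigenvectors of $A(0,\xi)$ for the eigenvalue $\lambda(0,\xi)=1$, normalized by $\nabla_U\lambda(0,\xi)\cdot r=l\cdot r=1$. Write $U^\perp=U-(l\cdot U)r$. The short pulse initial data are
\begin{equation}\label{data}
U(1,x)=\begin{cases}\al V\big(\f{\rho-1}{\de},\om\big)r(\om)+U^\perp(1,x),&1-\de\le\rho\le1,\\ 0,&\rho>1,\end{cases}
\end{equation}
and they are smooth in the closed shell. The profile $V(z,\om)$, $-1\le z\le0$, has the shape of a blast wave, that is, a jump followed by an expansion into a negative phase:
\begin{equation}\label{prof}
\|V\|_{C^2}\le M_0,\qquad \p_zV\ge M_0^{-1},\qquad V(0,\cdot)\ge M_0^{-1},\qquad V(-1,\cdot)\le-1 .
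\end{equation}
Let $\Om_i$ be the rotation fields of $\Sp$. We impose the outgoing constraint condition
\begin{equation}\label{out}
|\mathcal Z^IU|+\al^{-1/2}|\mathcal Z^IU^\perp|\le M\al\quad\text{at }t=1,\qquad |I|\le N_0,\quad \mathcal Z\in\Big\{\f\de\al(\p_t+\p_\rho),\ \de\p_\rho,\ \Om_i\Big\},
\end{equation}
in which time derivatives are computed from \eqref{sys}. The data are called \emph{compatible} if they satisfy the usual compatibility conditions of all orders for a shock of the fastest family. This means that \eqref{sys}, \eqref{data} and the Rankine--Hugoniot conditions can be solved in formal Taylor series along $\{1\}\times\Gamma$.

The slow time, the width and the amplitude of the pulse are
\[
s(t,\om)=\f\al\de\int_1^tJ(t',\om)^{-1/2}dt',\qquad \ell=\de\sqrt{1+s},\qquad \be=2\p_t\ell=\f{\al}{\sqrt{J(t,\om)(1+s)}} .
\]

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)}, and fix $\Gamma$ and $M_0\ge2$. There is an integer $N_0$, and for every $M$ there are $\al_0,C'>0$, such that the following holds for $0<\de\le\al\le\al_0$ and all compatible data satisfying \eqref{data}--\eqref{out}.

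There is a unique pair of $C^\infty$ functions, $\psi$ on $[1,\infty)\times\Sp$ with $\psi(1,\cdot)=0$, and $U$ on the wave zone
\[
\mathcal D=\{t\ge1,\ -\ell(t,\om)\le\rho-t\le\psi(t,\om)\},
\]
such that $U$ solves \eqref{sys}, \eqref{data}, and $\{\rho=t+\psi\}$ is a Lax shock of the fastest family between $U$ and the state $0$. All characteristics leave $\mathcal D$ through the inner boundary $\rho=t-\ell$, where no condition is imposed. Moreover, there is a positive $\Psi_\infty\in C^2(\Sp)$ such that
\begin{gather}
\Big|\f\psi\ell-\Psi_\infty(\om)\Big|+\Big|\f U\be-\f{\rho-t}{\ell}\,r(\om)\Big|\le C'(1+s)^{-1/16}\quad\text{in }\mathcal D,\label{asym}\\
\Big|\f12\Psi_\infty(\om)^2-\int_{-1}^0\max\{V(z,\om),0\}\,dz\Big|\le C'\al^{1/8}.\label{area}
\end{gather}
\end{theorem}

\begin{corollary}[Landau's law]\label{cor}
Put $\mathfrak a(\om)=\sqrt{\al\de}\,J_\infty^{-1/4}\Psi_\infty$. For fixed data, as $t\to\infty$, uniformly in $\mathcal D$,
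\begin{align*}
d=3:&\qquad \psi=\mathfrak a\sqrt{\log t}+O(1),&U&=\f{\rho-t}{t\log t}\,r+O\Big(\f1{t\log t}\Big);\\
d=2:&\qquad \psi=\big(\sqrt2\,\mathfrak a+o(1)\big)t^{1/4},&U&=\f{\rho-t}{2t}\,r+o(t^{-3/4}).
\end{align*}
In particular the jump of $U$ is asymptotic to $\mathfrak a\,r\,t^{-1}(\log t)^{-1/2}$ if $d=3$, and to $2^{-1/2}\mathfrak a\,r\,t^{-3/4}$ if $d=2$.
\end{corollary}

\begin{remark}
The following systems satisfy (H1)--(H3).

(1) The full Euler equations for mass, momentum and energy of a polytropic gas, near a state of rest. The eigenvalues are $v\cdot\xi$ and $v\cdot\xi\pm c|\xi|$, where $v$ is the velocity and $c$ the sound speed. The theorem uses the true jump conditions, so the front may create entropy and vorticity.

(2) The 3D steady Euler equations of a polytropic gas near a uniform stream of Mach number $\mathrm{Ma}>1$. The stream direction is the time, $U$ is the perturbation of the flux in that direction, $d=2$, and $h=|\xi|/\sqrt{\mathrm{Ma}^2-1}$. Corollary \ref{cor} is then Whitham's law for the front shock of a sonic boom, without axial symmetry.

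(3) The equation of \cite{LY} with $p=1$, written as a system for $U=(\p_t\phi+\f12(\p_t\phi)^2,\nabla\phi)$.
\end{remark}

\begin{remark}
Admissible data exist arbitrarily close to every smooth profile satisfying \eqref{prof}; see Appendix \ref{app}. The condition $V(-1,\cdot)\le-1$ is a normalization of $V(-1,\cdot)<0$, since a constant factor can be moved from $\al$ to $V$. The range $\de\le\al\le\al_0$ contains $\al=\de^{1-\ve_0}$ for every $0<\ve_0<1$ and small $\de$. In that case each $\p_t+\p_\rho$ in \eqref{out} costs $\de^{-\ve_0}$, as in the constraint of \cite{LY} for $p=1$. The initial gradient has size $\al/\de$ and can be arbitrarily large.
\end{remark}

\begin{remark}
In one dimension, decay to $N$-waves is classical \cite{Liu}. The global existence of multidimensional shock fronts was posed as a problem by Majda \cite[Section 4.6]{Ma2}. For potential flow, global shocks were constructed in \cite{CXY,God,LWY}. The closest earlier work is that of Ginsberg and Rodnianski \cite{GR}. They prove Landau's law in 3D without symmetry, for the irrotational equation with its own jump conditions, and for data close to an $N$-wave at a large initial time. Theorem \ref{main} treats the full Euler system and general systems, in 2D and 3D. The front need not be near a sphere, nor the profile near an $N$-wave. We know of no earlier global existence theorem for a shock front of the full unsteady Euler equations without symmetry.
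\end{remark}

\begin{remark}
The theorem has two limitations. First, as in \cite{GR}, the shock is present in the data; its birth from smooth data is not treated. Second, unlike \cite{GR}, we do not construct the solution behind the wave zone, where the rear shock of the $N$-wave lies, and we assume nothing there. For the Euler equations the vorticity made by the front is left in that region and does not disperse, so its global regularity is a different problem.
\end{remark}

The proof uses variables in which the expected solution becomes stationary. The system turns into a Burgers equation for the amplitude $a$ of the fastest wave, coupled to the other components $b$. The coupling decays in time, but it cannot be treated as a source term because it loses derivatives. Three steps remove this difficulty.

$\bullet$ The shock strength tends to zero, so the front becomes characteristic and Majda's estimates degenerate. Uniform estimates for weak shocks on bounded time intervals were obtained in \cite{FM,Me1} with microlocal symmetrizers. We use a chain of ordinary energy identities. Let $L$ be the derivative along the fastest characteristics. On the front $Lb$ is negligible, the trace of $La$ controls the angular derivatives of $b$ by (H3), and the angular derivatives of $a$ control the normal derivative of $b$. The idea of making shock conditions dissipative by differentiation is due to Blokhin; see \cite{BT}. For potential flow, the relation $Lb\approx0$ corresponds to the boundary condition used in \cite{GR}.

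$\bullet$ The energies are allowed to grow polynomially, but the exponent does not depend on the number of derivatives. Here we use the expansion of the flow, an ordering of the commutators, and a monotone weight in the spirit of \cite{Goo}. A loss independent of the order is also the basis of Christodoulou's descent scheme \cite{Ch1}.

$\bullet$ By interpolation, used in a similar way in \cite{BSV}, the middle derivatives grow so slowly that the coupling is integrable. The forced Burgers problem is then solved along characteristics.

Section \ref{s2} derives the rescaled problem and recalls the local theory. Section \ref{s3} states the bootstrap assumptions and treats the forced Burgers problem. Section \ref{s4} contains the basic energy inequality and the commuted equations, and Section \ref{s5} the higher order estimates. The proof is completed in Section \ref{s6}. We use the following conventions.
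\begin{itemize}
\item The constants $C$, and those implicit in $\les$, depend only on the system, $\Gamma$ and $M_0$.
\item The constants $C_N$ may also depend on $M$ and on the number $N$ of derivatives, where $N_0=2N$. No constant depends on $\al$, $\de$ or the time. The number $\al_0$ is chosen last.
\item We write $d'=(d-1)/2$.
\end{itemize}

\section{Some preliminaries}\label{s2}

\subsection{The system in ray coordinates}

We have $dx=(Dx_\Gamma+(\rho-1)D^2h)\,d\om+\nabla h\,d\rho$. The first matrix is positive definite on $\om^\perp$, and $\om\cdot\nabla h=h$. Hence
\begin{equation}\label{ray}
\p_j=\xi_j\p_\rho+Y_j,\qquad \sum_j\p_jh(\om)Y_j=0,\qquad \operatorname{div}_x\big(\nabla h(\om)\big)=\p_\rho\log J .
\end{equation}
Here the $Y_j$ are vector fields on $\Sp$. The fields $\rho Y_j$ are smooth in $(1/\rho,\om)$ up to $1/\rho=0$, and $|\rho Yg|$ is comparable to $|\Om g|$.

We need a smooth frame of the bundle $\ker l(\om)$. To have one, append to \eqref{sys} the decoupled equation $\p_tU_{m+1}=0$ with $U_{m+1}=0$. The new bundle is $\ker l\oplus\mathbb R\cong\ker l\oplus\mathbb Rr=\mathbb R^m$, which is trivial. This preserves symmetrizability, (H2) and (H3). Constant multiplicity is used only in Proposition \ref{local}, for the original system.

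Since $\ker l$ is the $S(0)$-orthogonal complement of $r$, we obtain a smooth matrix $R(\om)$ with first column $r$ and $R^TS(0)R=\mathsf n\,\mathrm{Id}$, where $\mathsf n=r\cdot S(0)r$. Write $U=Ru$ and $u=(u_1,u')$.

\begin{lemma}\label{frame}
System \eqref{sys} is equivalent to
\begin{equation}\label{usys}
\hat S(\p_t+\p_\rho)u+G\p_\rho u+\sum_j\hat A^jY_ju+Eu=0 .
\end{equation}
The matrices $\hat S,G,\hat A^j$ are symmetric and smooth in $(u,\om)$, and $\rho E$ is smooth in $(u,1/\rho,\om)$. At $u=0$,
\[
\hat S=\mathrm{Id},\quad G=\diag(0,-B),\quad \p_{u_1}G_{11}=1,\quad \hat A^j=\begin{pmatrix}\p_jh&\mathsf c_j^T\\ \mathsf c_j&*\end{pmatrix},\quad E_{11}=\tfrac12\p_\rho\log J ,
\]
with $B(\om)>0$. The vector $\mathsf c(\zeta)=\sum_j\zeta_j\mathsf c_j$ satisfies
\begin{equation}\label{ell}
\mathsf c(\zeta)\cdot B^{-1}\mathsf c(\zeta)\gtrsim|\zeta|^2\qquad\text{if }\zeta\cdot\nabla h(\om)=0 .
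\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{sys} by $\mathsf n^{-1}R^TS(U)$. This gives \eqref{usys} with
\[
\hat S=\mathsf n^{-1}R^TSR,\quad \hat A^j=\mathsf n^{-1}R^TS\,Df^jR,\quad G=\sum_j\xi_j\hat A^j-\hat S,\quad E=\sum_j\hat A^jR^{-1}Y_jR .
\]
At $u=0$ we have $\hat A^j=R^{-1}Df^jR$. The form of $G$ follows because $1$ is the largest eigenvalue of $A(0,\xi)$ and is simple. First order perturbation of this eigenvalue gives $\hat A^j_{11}=\p_jh$ and $\p_{u_1}G_{11}=\nabla_U\lambda\cdot r=1$. Second order perturbation gives $\mathsf c(\zeta)\cdot B^{-1}\mathsf c(\zeta)=\f12D^2h(\xi)[\zeta,\zeta]$. By (H3) this form vanishes only on $\mathbb R\xi$, and $\xi\cdot\nabla h=1$, so \eqref{ell} holds. Finally, by symmetry and \eqref{ray},
\[
2\mathsf nE_{11}=\sum_jY_j\big(r\cdot S(0)Df^j(0)r\big)=\operatorname{div}_x(\mathsf n\nabla h)=\mathsf n\,\p_\rho\log J.\qedhere
\]
\end{proof}

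\subsection{Self-similar variables}

Define the following functions of $t$:
\begin{gather*}
\si=\log\Big(1+\f\al\de\int_1^t(t')^{-d'}dt'\Big),\qquad T=\f{dt}{d\si}=\f\de\al e^\si t^{d'},\qquad \tau=\f Tt,\qquad\theta=1+\tau,\\
\ve^2=\al t^{-d'}e^{-\si/2},\qquad \ka=\ve\tau,\qquad \nu=\ve^{1/2}.
\end{gather*}
Thus $\si$ is the new time, $\ve^2$ is the size of the solution, and $\ka$ will be the weight of an angular derivative. We have $\p_\si\log t=\tau$ and $\tau_\si=\tau(1+(d'-1)\tau)$, with $\tau(0)=\de/\al\le1$. So $\tau\le2$ if $d=2$, and $\tau=\de/\al+\log t$ if $d=3$. It follows that $\nu$ decreases and that
\begin{equation}\label{scales}
\begin{gathered}
|\theta_\si|\le\theta\le3+\log t,\qquad |\p_\si^j\ve|\le C_j\theta^j\ve,\qquad |\p_\si^j\ka|\le C_j\theta^j\ka,\qquad \theta^j\ve\le C_j\nu,\\
\nu\le\al^{1/4}e^{-\si/8},\qquad \exp\int_0^\si\theta=te^\si\le\nu^{-8}.
\end{gathered}
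\end{equation}

Put $\mu=\ell/(\de e^{\si/2})$ and $k=\p_\si\log(1+s)$. Then $\mu=1$ at $\si=0$, and
\[
(\mu^2)_\si+\mu^2=k\mu^2=t^{d'}J(t,\om)^{-1/2}.
\]
The right side is a smooth positive function of $(1/t,\om)\in[0,1]\times\Sp$, and $|\p_\si^jt^{-1}|\le C_j\theta^j/t$ is bounded. Therefore $\mu^{\pm1}$ and $k^{\pm1}$ are bounded with all their $(\si,\om)$-derivatives. We also have
\begin{equation}\label{ident}
\be=\f{k\ell}T=k\mu\ve^2,\qquad \f\ell t=\mu\ve\ka,\qquad \int_{\si'}^\si k=\si-\si'+O(1).
\end{equation}

The new unknowns and space variables are
\[
u=\be\Lambda W,\quad \Lambda=\diag(1,\ve\,\mathrm{Id}),\quad W=(a,b),\qquad \Psi=\f\psi\ell,\quad P=1+\Psi,\qquad z=\f{\rho-t}\ell,\quad y=\f{1+z}P .
\]
The wave zone is $0\le y\le1$, and the shock is $y=1$. Set
\[
q_i=\ka\Om_iP,\qquad \W=(W,P,P_\si,q).
\]
A function of $(\si,y,\om,\W)$ is called \emph{regular} if it and all its derivatives are bounded, uniformly in $\si$, $\de$ and small $\al$, when $\W$ ranges over a compact set with $P\ge\f12$. We write $\R$ for any function for which all these bounds have an extra factor $\nu$. By \eqref{scales}, a regular function multiplied by $\ve\tau^j$ is of type $\R$.

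\begin{lemma}\label{resc}
In the variables $(\si,y,\om)$, system \eqref{sys} reads
\begin{equation}\label{Wsys}
\LL W:=\A^\si W_\si+\A^yW_y+\ka\sum_i\A^i\Om_iW=\big(\tfrac k2a,0\big)+\R .
\end{equation}
The matrices are symmetric, and
\begin{gather*}
\A^\si=\Lambda\hat S\Lambda=\diag(1,0)+\R,\qquad \A^i=\begin{pmatrix}0&\C_i^T\\ \C_i&0\end{pmatrix}+\R,\\
\A^y=\diag(c,-P^{-1}\B)-\f yP\sum_iq_i\A^i+\R,\qquad c=\f{k(a-z/2)-yP_\si}P .
\end{gather*}
Here $\B=B/\mu$, the vectors $\C_i(\si,\om)$ are regular, and $\sum_{i,j}(\C_i\cdot\B^{-1}\C_j)\Om_i\Om_j$ is uniformly elliptic on $\Sp$. The Rankine--Hugoniot conditions on $y=1$ are
\begin{equation}\label{BC}
b=-a\B^{-1}\sum_i\C_iq_i+\R,\qquad P_\si=\tfrac k2(a-\Psi)+Q(q)+\R .
\end{equation}
In \eqref{BC}, $Q$ is a quadratic form with regular coefficients depending on $(\si,\om)$, and the terms $\R$ depend only on $(\si,\om,a,P,q)$. The shock is a Lax shock if $a>0$.
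\end{lemma}

\begin{proof}
First use the variables $(\si,z,\om)$. The operators $T(\p_t+\p_\rho)$, $T\p_\rho$ and $Y_j$ become
\[
\p_\si-\tfrac k2z\p_z,\qquad k\be^{-1}\p_z,\qquad Y_j-z(Y_j\log\mu)\p_z .
\]
Also $\rho/t=1+\mu\ve\ka z$. Choose regular $\C_i$ with $\sum_i\C_i\Om_i=\sum_j\mathsf c_j\,tY_j|_{\rho=t}$. The ellipticity follows from \eqref{ray} and \eqref{ell}.

Multiply \eqref{usys} by $T\be^{-1}\Lambda$. Lemma \ref{frame} and \eqref{ident} give
\[
k\be^{-1}\Lambda G\Lambda=\diag(ka,-\B)+\R,\qquad T\sum_j\Lambda\hat A^j\Lambda Y_j=\ka\sum_i\A^i\Om_i .
\]
In the second identity the upper left entry vanishes at $u=0$ by \eqref{ray}. The terms containing $Y_j\mu$ or $Y_j\be$ have a factor $\ka$, so they are of type $\R$. The same is true of all remaining coefficients of order zero, except in the upper left entry. That entry is
\[
\p_\si\log\be+\tfrac T2\p_\rho\log J(\rho,\om)+\R=-\tfrac k2+\tfrac T2\big(\p_\rho\log J(\rho,\om)-\p_t\log J(t,\om)\big)+\R=-\tfrac k2+\R .
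\]
Passing from $z$ to $y$ replaces $\p_z$, $\p_\si$, $\ka\Om_i$ by $P^{-1}\p_y$, $\p_\si-yP^{-1}P_\si\p_y$, $\ka\Om_i-yP^{-1}q_i\p_y$. This proves \eqref{Wsys}.

The jump condition is $\sum_j(\xi_j+\zeta_j)f^j(U)=(1+\psi_t)U$, where
\[
\zeta=-Y\psi=-\ve\mu\big(\ka\,tY|_{\rho=t}P+\R\big),\qquad \zeta\cdot\nabla h=0 .
\]
Lax's parametrization of the Hugoniot curve, which is smooth in the parameters $(\zeta,\om)$, gives
\[
u'=u_1\big(B^{-1}\mathsf c(\zeta)+O(|u_1|+|\zeta|^2)\big),\qquad 1+\psi_t=h(\xi+\zeta)+u_1\big(\tfrac12+O(|u_1|+|\zeta|)\big).
\]
Indeed, $(1,B^{-1}\mathsf c(\zeta))$ is the fastest eigenvector at $(0,\xi+\zeta)$ up to $O(|\zeta|^2)$. We have $h(\xi+\zeta)=1+\f12D^2h(\xi)[\zeta,\zeta]+O(|\zeta|^3)$ and $\psi_t=\be(\f12\Psi+k^{-1}P_\si)$. Dividing the first relation by $\be\ve$ and the second by $\be/k$ yields \eqref{BC}. By the normalization of $r$, the Lax branch is $u_1>0$.
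\end{proof}

Let $Z$ denote any of $\p_\si,\p_y,\Om_i$, and put $L=\p_\si+c\p_y$. We can rewrite \eqref{Wsys} and \eqref{BC} as
\begin{equation}\label{burg}
La-\tfrac k2a=\vp_1,\qquad b_y=\vp_2;\qquad\qquad P_\si-\tfrac k2(a-\Psi)=\vp_3,\qquad b=\vp_4\quad\text{on }y=1 .
\end{equation}
Here $\vp_1,\vp_2$ are sums of terms $\R$, $\R\,ZW$ and $q_i\cdot(\text{regular})\cdot W_y$, while $\vp_3,\vp_4$ are sums of terms $\R$ and $q_i\cdot(\text{regular})$.

Let $\|F\|_j=\sum_{|I|\le j}\sup_{y,\om}|Z^IF|$. This is a function of $\si$ and includes time derivatives. At $\si=0$ the functions $\al T/\de$, $\ell/\de$, $\be/\al$ and $\ve^2/\al$ equal $1$ and have bounded derivatives. So \eqref{out} is equivalent to a bound for the $(\si,z,\om)$-derivatives of $W$ up to order $N_0$. The second condition in \eqref{BC} then bounds the derivatives of $P$, by induction on the number of $\p_\si$. Thus
\begin{equation}\label{init}
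a=V,\qquad P=1,\qquad \|W\|_{2N}+\|P\|_{2N}\le C_N\qquad\text{at }\si=0 .
\end{equation}

\subsection{The local theory}

We use the following known result.

\begin{proposition}\label{local}
Assume {\rm(H1)--(H3)}. There are a neighborhood $\mathcal O$ of $0$ and an integer $n_*$ with the following property. Let the data vanish outside a smooth closed hypersurface $\Sigma$, be smooth inside up to $\Sigma$, and take values in $\mathcal O$. Suppose that the jump at every point of $\Sigma$ is a nonzero outgoing Lax shock of the fastest family, and that the compatibility conditions of all orders hold. Then for a short time there is a unique solution with one smooth shock front which is smooth up to the front. The time of existence is bounded below in terms of $C^{n_*}$ bounds for the data and $\Sigma$, and a positive lower bound for the shock strength.
\end{proposition}

Weak shocks of an extreme, genuinely nonlinear and strictly convex family are uniformly stable \cite{Me1}, and (H1) implies the block structure condition \cite{Me2}. The proposition is therefore Majda's existence theorem \cite{Ma1}, together with the persistence of regularity given by the continuation theorem in \cite{Me3}.

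\section{Bootstrap assumptions and $L^\infty$ estimates of lower order derivatives}\label{s3}

Let $\ga=\f1{16}$, let $n$ be a large integer, and put $N=2n-4$. We assume that a smooth solution exists for $0\le\si\le\si_*$ and satisfies
\begin{gather}
\|a-z\|_j+\|b\|_j+\|P_\si\|_j\le M_je^{-\ga\si}\qquad\text{for }j=2\text{ and }j=n,\label{B1}\\
P\ge\tfrac12,\qquad a|_{y=1}\ge c_0,\qquad a|_{y=0}\le-\tfrac12-c_0 .\label{B2}
\end{gather}
The constants $c_0$ and $M_2$ will depend only on the system, $\Gamma$ and $M_0$. They determine $n$. The constant $M_n$ will also depend on $n$ and $M$. For small $\al$, the assumptions, \eqref{scales} and \eqref{BC} imply
\begin{gather}
\|\W\|_1+\|W\|_2\les1,\qquad \|(W,P,P_\si)\|_n\le C_N,\qquad\|q\|_{n-1}\le C_N\nu,\label{C1}\\
c|_{y=1}=\f{ka}{2P}+O(C_N\nu)\gtrsim1,\qquad -c|_{y=0}\gtrsim1,\qquad c_y=\f k2+O(e^{-\ga\si}).\label{C2}
\end{gather}

We order the derivatives as follows. Let $\iota(I)$ be the number of factors $\p_y$ in $Z^I$, and define
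\[
\operatorname{wt}(I)=2|I|-\iota(I),\qquad I'\prec I\iff |I'|\le|I|\ \text{ and }\ \operatorname{wt}(I')<\operatorname{wt}(I).
\]
Thus replacing a tangential derivative by $\p_y$ lowers the weight. In the next proposition the norms and this ordering refer to the variables $(\si,z,\om)$.

\begin{proposition}\label{low}
There are $c_0,\eta>0$, depending only on the system, $\Gamma$ and $M_0$, with the following property. Let $j\ge2$. Assume \eqref{B2} and $\|\vp_1\|_j+\|\vp_3\|_j\le\eta e^{-\ga\si}$. Then
\begin{gather}
P\ge1,\qquad a|_{z=\Psi}\ge2c_0,\qquad a|_{z=-1}\le-\tfrac12-2c_0,\qquad M_0^{-1}\le a_z\le M_0,\label{imp2}\\
\|a-z\|_j+\|P_\si\|_j\le M_j'e^{-\ga\si},\label{imp1}
\end{gather}
where $M_j'$ depends only on the system, $\Gamma$, $M_0$, $j$ and $\|V\|_{C^j}$.
\end{proposition}

\begin{proof}
In these variables $L=\p_\si+k(a-z/2)\p_z$. By \eqref{B2}, $Lz<0$ on $z=-1$, and $L(z-\Psi)=\f k2a-\vp_3>0$ on $z=\Psi$ if $\eta$ is small relative to $c_0$. So every backward integral curve of $L$ stays in the region and reaches $\si=0$.

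Put $v=a-z$. From \eqref{burg},
\begin{equation}\label{veq}
Lv+\tfrac k2v=\vp_1,\qquad La_z=ka_z(1-a_z)+\p_z\vp_1,\qquad \Psi_\si=\tfrac k2v|_{z=\Psi}+\vp_3 .
\end{equation}
For small $\eta$ the second equation leaves the interval $[M_0^{-1},M_0]$ invariant. It also gives $(L+k)(a_z^{-1}-1)=-a_z^{-2}\p_z\vp_1$. Integrating with \eqref{ident}, we obtain
\[
|v|+|v_z|+|\Psi_\si|\les e^{-\ga\si},\qquad|\Psi|\les1,
\]
with constants independent of $c_0$.

The trace $\bar a=a|_{z=\Psi}$ solves $\bar a_\si=-\f k2v_z\bar a+a_z\vp_3+\vp_1$. Hence $\bar a\ge C^{-1}-C\eta\ge2c_0$ for a suitable $c_0$, which we take smaller than $1/(16M_0)$. Then $\Psi_\si+\f k2\Psi>0$, so $P\ge1$. On $z=-1$ we have $a_\si=-k(a+\f12)a_z+\f k2a+\vp_1$. When $a=-\f12-2c_0$, this is at most $k(2c_0M_0-\f14)+\eta<0$. Since $V(-1,\cdot)\le-1$, we have proved \eqref{imp2}.

Now let $1\le|I|\le j$ and $Z^I\ne\p_z$. Differentiating the first equation in \eqref{veq} gives
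\[
LZ^Iv+(\iota(I)+1)\,k\big(\tfrac12+v_z\big)Z^Iv=Z^I\vp_1+\cdots .
\]
Each omitted term is a bounded function times one or two derivatives $Z^{I'}v$ with $I'\prec I$. The initial values of $Z^Iv$ are bounded through the equation in terms of $\|V\|_{C^j}$. Since $v_z$ is integrable in $\si$ and $\ga<\f12$, induction on $\operatorname{wt}(I)$ gives $Z^Iv=O(e^{-\ga\si})$. By induction on $|I|$, the last equation in \eqref{veq} then gives $\p_\si Z^I\Psi=\f k2v_zZ^I\Psi+O(e^{-\ga\si})$. So $Z^I\Psi$ is bounded, and \eqref{imp1} follows.
\end{proof}

The functions $\vp_i$ contain first derivatives of $W$ and $P$. To apply the proposition with $j=n$, we therefore need one more derivative than \eqref{B1} provides. It will come from the energy estimates.

\section{The energy inequality and the commuted equations}\label{s4}

In this section and the next we assume \eqref{B1} and \eqref{B2}. Unmarked integrals are over $[0,1]\times\Sp$ at fixed $\si$, and $\|\cdot\|_S$ is the $L^2(\Sp)$ norm on $y=1$. For a large constant $K$ and a vector $H=(H_1,H')$, set
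\[
w=e^{K\theta(y-1)},\qquad e[H]=\int w\,H\cdot\A^\si H .
\]
The energy $e[H]$ is comparable to $\int w(H_1^2+\ve^2|H'|^2)$.

\begin{lemma}\label{basic}
Let $0\le\iota\le N$ and $\LL H+\iota c_y(H_1,0)=F$. If $K\ge C$ and $\al$ is small, then
\[
\f{d}{d\si}e[H]+\f1C\|H\|_S^2+\f{K\theta}C\int w|H|^2\le\big(CK\theta+C_Ne^{-\ga\si}\big)e[H]+C\|H'\|_S^2+\f C{K\theta}\int w|F|^2,
\]
where $C$ is independent of $K$ and $N$.
\end{lemma}

\begin{proof}
The rotation fields are divergence free. Multiplying the equation by $2wH$ gives
\begin{align*}
\f{d}{d\si}e[H]+\Big[\int_{\Sp}wH\cdot\A^yH\Big]_{y=0}^{y=1}
={}&\int wH\cdot\Big(\p_\si\A^\si+\p_y\A^y+\ka\sum_i\Om_i\A^i\Big)H\\
&+\int H\cdot(w_\si\A^\si+w_y\A^y)H+2\int w\big(H\cdot F-\iota c_yH_1^2\big).
\end{align*}
By \eqref{C1}, $\A^y=\diag(c,-P^{-1}\B)+O(C_N\nu)$. So \eqref{C2} shows that $\A^y<0$ on $y=0$, and that $H\cdot\A^yH\ge C^{-1}|H|^2-C|H'|^2$ on $y=1$. In the interior,
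\[
w_yH\cdot\A^yH\le K\theta w\big(CH_1^2-C^{-1}|H|^2\big),\qquad|w_\si|\le K\theta w,\qquad-\iota c_y\le C_Ne^{-\ga\si}.
\]
The first integral on the right is at most $C\int w|H|^2$ and is absorbed for large $K$. The term with $F$ is handled by Cauchy's inequality.
\end{proof}

Define the pointwise quantities
\[
|F|_*=|F|+|F_\si|+|F_y|+\ka|\Om F|,\qquad \N_I=1+\sum_{I'\prec I}|Z^{I'}\W|_*+\nu\sum_{|I'|\le N}|Z^{I'}\W|_* .
\]
For a function defined only on $y=1$, the term $F_y$ is omitted. The terms in $\N_I$ either have lower weight than $I$ or carry the small factor $\nu$. Only these terms will be allowed to have constants depending on $N$.

\begin{lemma}\label{comm}
Let $|I|\le N$, $\iota=\iota(I)$, $\dot W=(\dot a,\dot b)=Z^IW$ and $\dot P=Z^IP$.

{\rm(1)} We have $\LL\dot W+\iota c_y(\dot a,0)=F_I$, where
\[
|F_I|\le C|Z^I\W|+C_N\N_I,\qquad |F_I|_*\le C|Z^I\W|_*+C_N\N_I .
\]

{\rm(2)} If $\iota\ge1$, then $|\dot b|_*\le C_N\N_I$.

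{\rm(3)} If $\iota=0$, then on $y=1$, with $\C=\sum_i\C_i\Om_i$ and $|G_1|_*+|G_2|_*+|G_3|_*\le C_N\N_I$,
\begin{equation}\label{cBC}
\dot b=-a\B^{-1}\ka\C\dot P+G_1,\qquad \dot P_\si=\tfrac k2(\dot a-\dot P)+G_2,\qquad Z^Iq=\ka\Om\dot P+G_3 .
\end{equation}
\end{lemma}

\begin{proof}
Every error term below is a regular function times a product of derivatives of $\W$. Each factor has order at most $N$, and the total order is at most $N+1$. All factors but the highest have order at most $n-2$, so by \eqref{C1} they are bounded by $C_N$ in $\|\cdot\|_1$. Hence the term is \emph{harmless}, meaning that $|\cdot|_*\le C_N\N_I$, in each of three cases:
\begin{itemize}
\item all its factors are $Z^{I'}\W$ with $I'\prec I$;
\item its coefficient is of type $\R$;
\item a factor other than the highest is $q$ or a derivative of $q$.
\end{itemize}
For $|I|\le1$ the lemma follows from \eqref{C1} and $\N_I\ge1$. Let $|I|\ge2$.

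(1) Apply $Z^I$ to \eqref{Wsys}. The right side gives $(\f k2\dot a,0)$ and harmless terms. The matrices $\A^\si-\diag(1,0)$ and $\ka\A^i$ are of type $\R$, so the commutators with $\A^\si\p_\si$ and $\ka\A^i\Om_i$ are harmless. The remaining commutator is a sum of terms
\[
Z^{I_1}\A^y\cdot\p_yZ^{I_2}W,\qquad|I_1|\ge1,
\]
where $I_1$ and $I_2$ are complementary subwords of $I$. The weight of $\p_yZ^{I_2}$ is $\operatorname{wt}(I)-\operatorname{wt}(I_1)+1$. This is smaller than $\operatorname{wt}(I)$ unless $Z^{I_1}=\p_y$. After expanding $Z^{I_1}\A^y$ by the chain rule, only two terms are left:
\[
(\p_\W\A^y\cdot Z^I\W)\,W_y\qquad\text{and}\qquad\iota\,(\p_y\A^y)\dot W .
\]
The first has no combinatorial factor, and its coefficients are controlled by the first bound in \eqref{C1}. It gives the terms with the constant $C$. In the second, the total derivative $\p_y\A^y$ equals $\diag(c_y,0)$ up to $O(C_N\nu)$ in $\|\cdot\|_1$, because $P^{-1}\B$ does not depend on $y$.

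(2) Write $Z^I=Z^{I'}\p_y$. Then $\dot b=Z^{I'}\vp_2$. The terms coming from $\R$ and $\R\,ZW$ are harmless. In a term coming from $q_i\cdot(\text{regular})\cdot W_y$, either all derivatives fall on $W_y$ and the factor $q_i$ remains, or all factors have lower weight than $I$.

(3) The function $G_3$ is a sum of terms $(\p_\si^j\ka)Z^{I'}P$ with $j\ge0$ and $|I'|\le|I|$, so it is harmless. Now apply $Z^I$ to \eqref{BC}. The terms where $Z^I$ falls entirely on $a$ in the product $a\B^{-1}\C_iq_i$, or entirely on one factor of $Q(q)$, keep a factor $q$. All other terms not displayed in \eqref{cBC} have lower weight or a coefficient of type $\R$.
\end{proof}

\section{$L^2$ estimates of higher order derivatives}\label{s5}

\subsection{Estimates on the shock front}

Lemma \ref{basic} needs the trace of $H'$. The next lemma provides it for the first derivatives of $\dot W$ in a triangular order. We keep the notation of Lemma \ref{comm} and set
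\[
\HH_I=\|\dot a\|_S+\theta\|\dot P\|_S+\theta\|\ka\Om\dot P\|_S+C_N\|\N_I\|_S .
\]

\begin{lemma}\label{front}
For $|I|\le N$,
\begin{gather}
\|\dot b\|_S+\|L\dot b\|_S\les\HH_I,\qquad \|\ka\Om\dot b\|_S\les\|L\dot a\|_S+\HH_I,\qquad \|\dot b_y\|_S\les\|\ka\Om\dot a\|_S+\HH_I,\label{chain}\\
\big\||Z^I(P,P_\si,q)|_*\big\|_S\les\big\||\dot W|_*\big\|_S+\HH_I .\label{Ptr}
\end{gather}
\end{lemma}

\begin{proof}
If $\iota\ge1$, then $Z^I(P,P_\si,q)=0$ and Lemma \ref{comm}(2) gives the result. Let $\iota=0$, and write $\equiv$ for equality on $y=1$ up to a function with $\|\cdot\|_S\les\HH_I$.

By \eqref{cBC}, $Z^I\W\equiv0$. In particular $\dot b\equiv0$ and $F_I\equiv0$. The parts of $\LL\dot W$ containing $\R$ or $q$ are bounded by $C_N\nu|\dot W|_*$. So the two rows of the commuted system give
\begin{equation}\label{rows}
L\dot a\equiv-\sum_i\C_i\cdot\ka\Om_i\dot b,\qquad \dot b_y\equiv P\B^{-1}\ka\C\dot a .
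\end{equation}
The second relation is the last estimate in \eqref{chain}.

Differentiate the first identity in \eqref{cBC} in $\si$, and use $|\ka_\si|\les\theta\ka$ and the second identity. This gives
\[
\dot b_\si\equiv-a\B^{-1}\ka\C\dot P_\si\equiv-\tfrac{ka}2\B^{-1}\ka\C\dot a .
\]
By \eqref{C2} and \eqref{rows}, on the other hand, $c\,\dot b_y\equiv\f{ka}2\B^{-1}\ka\C\dot a$. The two expressions cancel, and $L\dot b\equiv0$.

Next apply $\ka\Om_i$ to the first identity in \eqref{cBC}, and insert the result in \eqref{rows}:
\[
\ka\Om_i\dot b\equiv-a\ka^2\sum_j\B^{-1}\C_j\Om_i\Om_j\dot P,\qquad a\ka^2\sum_{i,j}(\C_i\cdot\B^{-1}\C_j)\Om_i\Om_j\dot P\equiv L\dot a .
\]
Since $a\ge c_0$ and $\ka\le1$, the $H^2$ elliptic estimate on $\Sp$ yields $\ka^2\|\Om^2\dot P\|_S\les\|L\dot a\|_S+\HH_I$. This proves the middle estimate in \eqref{chain}.

Finally, \eqref{cBC} gives $|\dot P|_*\equiv0$ and
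\[
|\dot P_\si|_*\les|\dot a|_*+|\dot P|_*+|G_2|_*,\qquad |Z^Iq|_*\les\theta|\ka\Om\dot P|+|\dot P_\si|_*+\ka^2|\Om^2\dot P|+|G_3|_* .
\]
These imply \eqref{Ptr}.
\end{proof}

\subsection{A growth rate independent of the order}

\begin{proposition}\label{high}
There is a constant $C_*\ge1$, depending only on the system, $\Gamma$ and $M_0$, such that for small $\al$,
\[
\|W\|_{N-2}+\|P\|_{N-2}\le C_N\nu^{-C_*}\qquad\text{on }[0,\si_*].
\]
\end{proposition}

\begin{proof}
For a constant $K_1\ge1$, define the energies and the fluxes
\begin{align*}
\E_I&=e[\dot W]+e[\dot W_y]+K_1\sum_ie[\ka\Om_i\dot W]+K_1^2e[L\dot W]+\theta\big(\|\dot P\|_S^2+\|\ka\Om\dot P\|_S^2\big),\\
\F_I&=\big\||Z^I\W|_*\big\|_S^2+\int w|Z^I\W|_*^2,\qquad\qquad \G_I=1+\sum_{I'\prec I}\F_{I'}+\nu^2\sum_{|I'|\le N}\F_{I'} .
\end{align*}
Then $\|\N_I\|_S^2+\int w\N_I^2\le C_N\G_I$. Also $\|\dot a\|_S^2=\int\p_y(yw\dot a^2)\les K\theta\int w(\dot a^2+\dot a_y^2)$. Therefore
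\begin{equation}\label{Hest}
\HH_I^2\le CK\theta\E_I+C_N\G_I .
\end{equation}

\textbf{Step 1. One more derivative.} Let $X$ be the identity, $\p_y$, $\ka\Om_i$ or $L$. The sum $\sum_X|X\dot W|$ is comparable to $|\dot W|_*$. By \eqref{C1} and $|\ka_\si|\les\theta\ka$, we have $|[\LL,X]\dot W|\les\theta|\dot W|_*$. If $\iota\ge1$, then $\dot a=\p_yZ^{I'}a$ with $I'\prec I$, so $|\iota[X,c_y]\dot a|\le C_N\N_I$. Hence $H=X\dot W$ satisfies the equation in Lemma \ref{basic} with
\[
|F|\le C\theta|\dot W|_*+C|Z^I(P,P_\si,q)|_*+C_N\N_I .
\]
Using $w\le1$ and \eqref{Ptr}, we obtain
\begin{equation}\label{Fest}
\f1{K\theta}\int w|F|^2\le\f{C\theta}K\int w|\dot W|_*^2+\f CK\big\||\dot W|_*\big\|_S^2+C\HH_I^2+C_N\G_I .
\end{equation}

\textbf{Step 2. The boundary terms.} Add the inequalities of Lemma \ref{basic} for all $X$, with the coefficients appearing in $\E_I$. By \eqref{chain}, the terms $C\|H'\|_S^2$ contribute at most
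\[
C\|\ka\Om\dot a\|_S^2+CK_1\|L\dot a\|_S^2+CK_1^2\HH_I^2 .
\]
The left side contains $C^{-1}\big(K_1\|\ka\Om\dot W\|_S^2+K_1^2\|L\dot W\|_S^2\big)$. Fix $K_1$ so large that half of this absorbs the first two terms. Then fix $K$ so large that the first two terms on the right of \eqref{Fest} are absorbed too. Both $K_1$ and $K$ are independent of $N$, and we now include them in $C$.

The derivative of the last term of $\E_I$ is at most $C\theta\E_I+C(\theta\E_I\F_I)^{1/2}$. By \eqref{Ptr},
\[
\F_I\les\big\||\dot W|_*\big\|_S^2+\int w|\dot W|_*^2+\HH_I^2 .
\]
Together with \eqref{Hest}, these estimates give
\begin{equation}\label{EI}
\f{d}{d\si}\E_I+\f1C\F_I\le\big(C\theta+C_Ne^{-\ga\si}\big)\E_I+C_N\G_I .
\end{equation}

\textbf{Step 3. Summation.} Let $\E=\sum_{|I|\le N}\eta_N^{\operatorname{wt}(I)}\E_I$. If $\eta_N>0$ is small depending on $C_N$, the terms $\F_{I'}$ with $I'\prec I$ in \eqref{EI} are absorbed in the sum. The terms with $\nu^2$ are then absorbed for small $\al$. Thus
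\[
\f{d}{d\si}\E\le\big(C\theta+C_Ne^{-\ga\si}\big)\E+C_N .
\]
By \eqref{init}, $\E(0)\le C_N$. Gronwall's inequality and \eqref{scales} yield $\E\le C_N\exp(C\int_0^\si\theta)\le C_N\nu^{-8C}$. The energies control $Z^IW$ in $L^2$ with the weight $\ve^2w\gtrsim\nu^{4+8K}$, and $Z^IP$ with the weight $\theta\ge1$. The Sobolev inequality in at most three dimensions finishes the proof.
\end{proof}

\section{Global existence and Landau's law}\label{s6}

\subsection{Closing the bootstrap assumptions}

The bounds \eqref{imp2} and \eqref{imp1} control the change of variable from $z$ to $y$ in $C^j$. So they imply \eqref{imp1} in the variables $(\si,y,\om)$, with a constant $M_j''$ having the same dependence as $M_j'$. We take $c_0$ from Proposition \ref{low} and $M_2=2M_2''+2$. These determine $C_*$. We then fix
\[
n\ge\max\{2C_*+6,\ n_*\},\qquad N=2n-4,\qquad N_0=2N,\qquad M_n=2M_n''+2 .
\]

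Extend $W$ and $P$ to $-1\le\si\le0$ by their Taylor polynomials of degree $N-2$ in $\si$. By \eqref{init} the extensions are bounded in $C^{N-2}$. Consider the slab $[\si-1,\si]\times[0,1]\times\Sp$ for $0\le\si\le\si_*$. There the $C^n$ norm of $(W,P)$ is at most $C_N$ by \eqref{C1}. The $C^{2n-6}$ norm is at most $C_N\nu(\si)^{-C_*}$ by Proposition \ref{high}, since $\nu$ decreases. Interpolation gives
\[
\|W\|_{n+1}+\|P\|_{n+1}\le C_N\nu^{-C_*/(n-6)}\le C_N\nu^{-1/2}.
\]
In particular $\|q\|_n\le C_N\nu^{1/2}$. By the structure of the $\vp_i$ in \eqref{burg}, and by \eqref{C1},
\begin{equation}\label{force}
\sum_{i=1}^4\|\vp_i\|_n\le C_N\nu^{1/2}\le C_N\al^{1/8}e^{-\ga\si}.
\end{equation}
The same bound holds in the variables $(\si,z,\om)$. It also holds for $\|b\|_n$, because $b=\vp_4-\int_y^1\vp_2\,dy'$. For small $\al$, Proposition \ref{low} now applies with $j=2$ and $j=n$. We conclude that \eqref{B1} holds with $M_j/2$ in place of $M_j$, and that \eqref{B2} improves to \eqref{imp2}.

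At $\si=0$, \eqref{force} follows directly from \eqref{init}, and \eqref{B2} from \eqref{prof}. So the improved bounds hold initially.

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

Suppose that compatible data satisfying the bootstrap bounds are given in the wave zone at a time $t_1\ge1$. Extend them smoothly to the interior, with $|U|\les\al$, and apply Proposition \ref{local}. The restriction to $\rho\ge t-\ell$ solves our problem for a short time.

This solution is unique. Indeed $\A^y<0$ on $y=0$, so all characteristics leave through the inner boundary. By the usual energy argument, any other smooth solution agrees with ours near that boundary for a short time. It can then be glued to our interior solution, and the uniqueness in Proposition \ref{local} applies.

On a bounded time interval, \eqref{B1} and \eqref{B2} bound $U$ and $\psi$ in $C^{n_*}$ and bound the shock strength from below. The local existence time is therefore uniform in $t_1$ on such an interval. Since the bootstrap assumptions have been strictly improved, the solution exists and satisfies them for all $\si\ge0$.

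By \eqref{B1}, $\Psi$ converges in $C^n$ to a limit $\Psi_\infty$ at the rate $e^{-\ga\si}$. Since $a|_{z=\Psi}\ge c_0$ and $a-z\to0$, we have $\Psi_\infty\ge c_0$. Moreover $U/\be=ar+O(\ve|b|)$ and $1+s=\mu^2e^\si$. This proves \eqref{asym}.

By \eqref{imp2}, $a$ has a unique zero $z_0(\si,\om)$. The first equation in \eqref{burg} can be written as $a_\si+\f k2\p_z(a^2-za)=\vp_1$ in the variables $(\si,z,\om)$. Together with the equation for $\Psi$, it gives
\[
\f{d}{d\si}\int_{z_0}^\Psi a\,dz=a|_{z=\Psi}\,\vp_3+\int_{z_0}^\Psi\vp_1\,dz=O\big(C_N\al^{1/8}e^{-\ga\si}\big).
\]
The integral equals $\int_{-1}^0\max\{V,0\}dz$ at $\si=0$ and tends to $\f12\Psi_\infty^2$. This proves \eqref{area} and Theorem \ref{main}.

For the corollary, fix $\al$ and $\de$, and note that $\be/\ell=s_t/(1+s)$. If $d=2$, then $s\sim2\f\al\de J_\infty^{-1/2}t^{1/2}$ and $\be/\ell\sim1/(2t)$, so the claim follows from \eqref{asym}. If $d=3$, then
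\[
s=\f\al\de J_\infty^{-1/2}\log t+O(1),\qquad\f\be\ell=\f{1+O(1/\log t)}{t\log t},\qquad\log t=\f\de\al(e^\si-1).
\]
By \eqref{force}, the $\vp_i$ and $b$ are $O(t^{-1/8})=O(e^{-\si})$. So \eqref{veq} gives $|a-z|+|\Psi-\Psi_\infty|=O(e^{-\si/2})=O(1/\ell)$, and the claim follows. \qed

\appendix
\section{Construction of short pulse initial data}\label{app}

\begin{proposition}
Let $V$ be smooth and satisfy \eqref{prof}, and let $N_0\ge2$. There is $M$ such that, for all small $\al$ and $0<\de\le\al$, there are compatible data satisfying \eqref{out} whose profile equals $V$ near $z=-1$ and equals $V+O(\al)$ in $C^{N_0}$. In particular this profile satisfies \eqref{prof} with $2M_0$ in place of $M_0$.
\end{proposition}

\begin{proof}
We work with formal Taylor series in $\si$ whose coefficients are smooth in $(y,\om)$. The norms $\|\cdot\|_j$ are taken at $\si=0$, where $\nu=\al^{1/4}$.

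If the right sides $\vp_i$ are given, then \eqref{burg} with $a=V$ and $P=1$ at $\si=0$ has a unique formal solution. The coefficients of $P$ and $a$ are found recursively, and $b$ by integration in $y$. This solution is a locally Lipschitz function of the $\vp_i$ in each norm $\|\cdot\|_j$. Conversely, since $q=\ka\Om P$, the map $(W,P)\mapsto(\vp_i)$ has size and Lipschitz constant $O(\nu)$ on bounded sets, from $\|\cdot\|_{j+1}$ to $\|\cdot\|_j$. Start from $\vp_i=0$ and iterate $N_1=4N_0+4$ times. We obtain $(\tilde W,P)$, bounded in every norm, which solves \eqref{Wsys} and \eqref{BC} with errors $O(\nu^{N_1})$ in every norm.

Keep this $P$. By the implicit function theorem, the second condition in \eqref{BC} can be solved exactly for $a$ on $y=1$, and the first then gives $b$. At $\si=0$, $y=1$ the matrix $\A^y$ is uniformly invertible, because $V(0,\cdot)>0$. So \eqref{Wsys} determines from these boundary values a formal solution in powers of $(\si,y-1)$. Each of its coefficients differs from that of $\tilde W$ by $O(\nu^{N_1})$ in every $C^j(\Sp)$. By Borel's lemma there is a smooth $W_0(y,\om)$ whose Taylor series at $y=1$ is this formal solution at $\si=0$, which equals $\tilde W|_{\si=0}$ near $y=0$, and which satisfies
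\[
\big\|W_0-\tilde W|_{\si=0}\big\|_{C^{N_0}}=O(\nu^{N_1}).
\]
The data $W_0$ are compatible by construction.

Let $W$ be the formal solution in $\si$ of \eqref{Wsys} with this $P$ and these data. At $\si=0$, the matrix $(\A^\si)^{-1}=\Lambda^{-1}\hat S^{-1}\Lambda^{-1}$ and its derivatives are $O(\nu^{-4})$. Induction on $j$ gives $\p_\si^j(W-\tilde W)=O(\nu^{N_1-4j})$ in $C^{N_0-j}$ for $j\le N_0$. Hence $\|W\|_{N_0}$ is bounded, which gives \eqref{out}. Finally we discard the decoupled component added in Section \ref{s2}.
\end{proof}

\end{document}
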